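# Khovanov homology on a fixed number of strands: PSPACE-completeness and arbitrary torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Przytycki and Silvero conjectured that the Khovanov homology of closed braids on a fixed number of strands can be computed in polynomial time. We disprove this. There is a constant $b$ such that, for knots given as closures of positive $b$-strand braids, deciding whether one Khovanov homology group vanishes is PSPACE-complete over every field. The same class of knots realises every finite abelian group as a Khovanov homology group. It also contains knots with torsion at exponentially many primes, so over $\mathbb Z$ the conjecture fails unconditionally.

## 1. Introduction

Maria [Ma] showed that Reshetikhin–Turaev invariants can be computed in polynomial time on diagrams of bounded carving-width. For the Jones polynomial of braids on a fixed number of strands, this goes back to Morton and Short [MoS]. The corresponding statement for Khovanov homology $Kh$ is the following conjecture.

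**Conjecture** (Przytycki–Silvero [PS, Conjecture 1.1(a)]). Computing the Khovanov homology of a closed braid with a fixed number of strands has polynomial time complexity in the number of crossings.

### Previous results

*Algorithms.* Przytycki and Silvero proved the conjecture for the extreme quantum degree of 4-braids. Kelomäki and Schütz [KS] proved it for 3-braids. They also proved it, for any fixed number of strands, in boundedly many homological degrees at either end of the complex. They remark that they know no promising candidate for a hardness reduction.

*Lower bounds.* Computing $Kh$ is #P-hard because the Jones polynomial is [JVW]. Schmidhuber et al. [S+] showed that increasingly accurate approximations of its ranks are DQC1-, BQP- and #P-hard. All these bounds come from the Jones polynomial, so they say nothing when the number of strands is fixed.

*Torsion.* Mukherjee and Schütz [MuS] realised $\mathbb Z/p^k$ for $p\in\{3,5,7\}$ and all $k$. The groups $\mathbb Z/2^k$ with $k\le 23$ were found in [M+]. Conjectures in [GOR] and [MuS] predict torsion of every prime order. To my knowledge, it was not known that infinitely many primes occur, even with no restriction on the link.

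### New results

Let $\mathcal P_b$ be the set of positive braid words on $b$ strands whose closure is a knot. We write $K$ for the closure and $N$ for the length of the word. There is an absolute constant $b_0$ such that Theorems A and B hold for every fixed $b\ge b_0$.

**Theorem A.** *Let $R$ be $\mathbb Z$ or a field. Given a word in $\mathcal P_b$ and integers $i,j$, it is PSPACE-hard to decide whether $Kh^{i,j}(K;R)\neq0$, even under the promise that this group is $0$ or $R$. If $R$ is a field, the problem is PSPACE-complete. Under the Exponential Time Hypothesis, it cannot be solved in time $2^{o(N/\log N)}$.*

**Theorem B.**
1. *Every finite abelian group is isomorphic to $Kh^{i,j}(K;\mathbb Z)$ for some word in $\mathcal P_b$ and some $i,j$.*
2. *For every $n\geq 1$ there are a word in $\mathcal P_b$ of length $O(n)$ and integers $i,j$ with*
$$Kh^{i,j}(K;\mathbb Z)\cong\bigoplus_{k=1}^{2^n}\mathbb Z/k .$$
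3. *Computing integral Khovanov homology on $\mathcal P_b$, as a sum of cyclic groups, has worst-case complexity $2^{\Theta(N)}$. This holds even when orders and multiplicities are written in binary.*

A closed $b$-braid diagram has carving-width at most $2b$. So Maria's theorem has no analogue for Khovanov homology over $\mathbb Z$, and none over a field unless $\mathrm P=\mathrm{PSPACE}$.

If the number of strands may vary, the whole top row of $Kh$ can be prescribed.

**Theorem C.** *For every finite simplicial complex $Y$ there are a positive braid knot $K$ and integers $i,j$ such that $Kh^{i-k,j}(K;\mathbb Z)\cong\widetilde H_k(Y)$ for all $k$, and $Kh^{*,j'}(K;\mathbb Z)=0$ for $j'>j$.*

### Method

Maria's algorithm views a diagram as a planar network of small boxes, called coupons. The coupons are put in standard position by isotopy and evaluated functorially across cuts that meet few strands. We work with similar networks of Bar-Natan's tangle complexes and use them to *build* diagrams. We design a network with small cuts whose evaluation in the top quantum degree is a prescribed chain complex, and then straighten the network into a braid.

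González-Meneses, Manchón and Silvero [GMS] expressed the extreme Khovanov homology of a diagram through the independence complex of a bipartite circle graph. Such complexes are conjecturally torsion-free [PS]. Our main new step, Proposition 2, uses half twists on three strands to obtain the independence complex of an *arbitrary* plane graph. Sections 4–6 then encode computations in these graphs while keeping the cuts small.

Coefficients are integral unless stated otherwise.

## 2. Coupon diagrams and their top complex

Let $A=\mathbb Z[x]/(x^2)$, with $\deg 1=1$ and $\deg x=-1$. Write $q$ for the shift in quantum degree and $e_i$ for the cap-cup generators of the Temperley–Lieb monoid. Let $[\![T]\!]$ be Bar-Natan's complex of a tangle diagram $T$, unnormalised and starting in homological degree $0$.

We use the following facts from [BN1, BN2].

- The complex of a diagram is the planar tensor product of the complexes of its pieces.
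- Any factor may be replaced by a homotopy equivalent one, for example by delooping and Gaussian elimination.
- For the closure of a positive word of length $N$, the Khovanov complex is obtained by replacing each circle by $A$ and shifting by $q^N$.

We need three standard complexes:

$$[\![\sigma_i]\!]=(\mathbf 1\to q\,e_i),\tag{1}$$

$$[\![\sigma_i\sigma_{i+1}\sigma_i]\!]\simeq\big(\mathbf 1\to q\,e_i\oplus q\,e_{i+1}\to q^2e_ie_{i+1}\oplus q^2e_{i+1}e_i\big),\tag{2}$$

$$[\![\sigma_i^p]\!]\simeq(\mathbf 1\to q\,e_i\to q^3e_i\to\cdots\to q^{2p-1}e_i)\qquad(p=2,3).\tag{3}$$

In (1) and (2), every matrix entry is a saddle up to sign. For (3), see [MuS, §3]; its maps will not matter.

To check (2), deloop the vertex $101$ of the cube of resolutions as $q^3e_i\oplus q\,e_i$. Cancel the first summand against the vertex $111$ and the second against $100$. The only new entry is a saddle, up to sign, from $001$ to $110$.

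A **coupon diagram** $\mathcal D$ is a link diagram whose crossings lie in disjoint boxes, the coupons. Each coupon contains a possibly rotated copy of $\sigma_1$ or of $\sigma_1\sigma_2\sigma_1$.

A **state** $s$ chooses one summand of (1) or (2) in each coupon. The *depth* of a summand is its distance from the right end of its complex. Let $d(s)$ be the sum of the depths, and let $\ell(s)$ be the number of circles in the resulting picture. Put
$$\mu(s)=\ell(s)-d(s),\qquad \mu^*=\max_s\mu(s).$$
Call $s$ **extremal** if $\mu(s)=\mu^*$.

Let $h$ be the top homological degree of the tensor product of the complexes (1) and (2) over all coupons. The state $s$ contributes $q^{h-d(s)}A^{\otimes \ell(s)}$ in homological degree $h-d(s)$. Its unique generator of highest quantum degree is $1\otimes\cdots\otimes1$, in degree $h+\mu(s)$.

The part of the tensor product in quantum degree $h+\mu^*$ is therefore free on the extremal states. We call it the **top complex** $T(\mathcal D)$ and grade it by depth.

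Suppose an arrow in one coupon leads from an extremal state $s$ to an extremal state $s'$. Then $\ell(s')=\ell(s)-1$, so the saddle is a merge and sends $1\otimes1$ to $1$. Thus *the coefficient of $s'$ in the differential of $s$ is just the sign of that arrow in the tensor product.*

A **slicing of width $b$** presents $\mathcal D$, up to planar isotopy, as a vertical stack of slices. Each slice consists of vertical strands together with one cup, one cap or one upright coupon. At most $b$ strands pass between consecutive slices.

**Lemma 1.** *Let $b$ be even. Given $\mu^*$ and a slicing of $\mathcal D$ of width $b$ with $\lambda\ge1$ slices, one can compute in polynomial time a word in $\mathcal P_b$ of length $O(b^2\lambda)$ and integers $i,j$ such that*
$$Kh^{i-k,j}(K)\cong H_k(T(\mathcal D))\ \text{ for all }k,\qquad Kh^{*,j'}(K)=0\ \text{ for }j'>j.$$

*Proof.* The number of strands at each level is even. Pad the top and bottom of each slice on the right with unnested turnbacks, so that both have $b$ endpoints.

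A padded cup or cap slice is a Temperley–Lieb diagram without closed loops. It is therefore a product of at most $b^2$ generators $e_r$. A padded coupon slice that originally had $p$ strands is the coupon times $e_{p+1}e_{p+3}\cdots e_{b-1}$.

We obtain a word in the letters $e_r$, $\sigma_r$ and $\sigma_r\sigma_{r+1}\sigma_r$. Its closure is $\mathcal D$ together with some circles that meet no coupon. This remains true after appending any word in the $e_r$, because all endpoints at the very top and bottom belong to the padding.

Replace each existing letter $e_r$ by $\sigma_r^2$. Then append at most $b^2$ letters $e_r$ and replace these by $\sigma_r^3$. Choose the appended letters so that the permutation of the whole braid is a $b$-cycle. The resulting word lies in $\mathcal P_b$.

Compute its homology using (1) and (2) at the coupons and (3) at the new twist regions. For a summand of the tensor product, the highest quantum degree is its total shift plus its number of circles. If some twist region is not at the last term of (3), move it to the last term. There are two cases.

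- The old term was a shifted $e_r$. Then the circles are unchanged and the shift grows by at least $2$.
- The old term was $\mathbf 1$. Then the number of circles changes by $1$ and the shift grows by at least $3$.

In both cases the highest quantum degree strictly increases. So in the top quantum degree every twist region sits at its last term, where its differential vanishes, and every circle is labelled $1$. This part of the complex is a shifted copy of $T(\mathcal D)$.

Explicitly, let the twist regions have exponents $p_1,p_2,\dots$, and let $c$ be the number of extra circles. Then
$$i=h+\sum_t p_t,\qquad j=N+h+\mu^*+c+\sum_t(2p_t-1).\qquad\blacksquare$$

## 3. From plane graphs to coupon diagrams

For a finite simple graph $G$, let $I(G)$ be the simplicial complex of its independent sets. Let $G'$ be obtained from $G$ by inserting three new vertices in every edge.

**Proposition 2.** *For a nonempty simple plane graph $G$, the coupon diagram $\mathcal D(G)$ constructed below satisfies*
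$$H_k(T(\mathcal D(G)))\cong\widetilde H_{k-1}(I(G'))\quad\text{for all }k.$$

### The cells

We work in a thin neighbourhood of $G$. Replace each vertex $v$ of degree $\delta$ by a polygon with $\delta+1$ sides (a bigon or monogon if $\delta\le1$). Call $\delta$ of its sides **rungs**, one facing each edge at $v$. Call the remaining side the **closing side**.

Replace each edge by a band joining the two rungs that face it. Put points $z_0,z_2,z_4,z_6,z_8$ along one long side of the band and $z_1,z_3,z_5,z_7$ along the other, so that the ends of the band are $z_0z_1$ and $z_7z_8$. Cut the band into seven triangles $\tau_k=z_{k-1}z_kz_{k+1}$, for $1\le k\le7$:

```
      z1-------z3-------z5-------z7
     /  \  τ2 /  \  τ4 /  \  τ6 /  \
    / τ1 \   / τ3 \   / τ5 \   / τ7 \
  z0-------z2-------z4-------z6-------z8
```

All segments $z_kz_{k+1}$ are called rungs. Each triangle has two rungs and one **outer side**.

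The triangles $\tau_1,\tau_3,\tau_5,\tau_7$ are **switches**. The polygons and the triangles $\tau_2,\tau_4,\tau_6$ are **vertex cells**. For these last three triangles, the closing side is the outer side.

Vertex cells correspond to the vertices of $G'$, and switches correspond to its edges. Every rung separates one vertex cell from one incident switch. For $v\in V(G')$, the rungs of its cell form a path $\Pi_v$ with the same endpoints as its closing side $c_v$.

Let $Z$ be the set of corners of all cells. We regard a set of sides as a graph on $Z$.

**Lemma 3.** *Let $F_0$ be a set of rungs containing at most one rung of each switch. Let $P$ be the set of rungs of any one cell. Then $F_0\cup P$ is a forest.*

*Proof.* The graph of all rungs consists of the disjoint paths $\Pi_v$, for $v\in V(G)$, joined by the paths $z_1z_2\cdots z_7$ of the bands. The interior vertices of the latter paths have degree two. Since $G$ has no loops, a cycle must traverse at least two bands completely. It then contains both rungs of $\tau_3$ in two different bands. But $P$ contains a rung of $\tau_3$ for at most one band. ∎

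### The diagram

Put a coupon $\sigma_1\sigma_2\sigma_1$ inside each switch, and join it by three *legs* to the corners of the switch. Put a coupon $\sigma_1$ on each closing side, with two legs running along that side to its endpoints.

For each $z\in Z$, thicken the star of legs at $z$ to a shaded disc. The boundaries of these discs, outside the coupons, are the strands of $\mathcal D(G)$.

The coupons are rotated so that the thickened legs attach as follows.

- For $\sigma_1$, one leg attaches between the two bottom endpoints and the other between the two top endpoints.
- For $\sigma_1\sigma_2\sigma_1$, one leg attaches between bottom endpoints 1 and 2, and one between top endpoints 1 and 2. The third attaches along the right side, between bottom endpoint 3 and top endpoint 3. This third leg goes to the common corner of the two rungs.

In any state the shading extends across the coupons, joining some of the legs. We record these connections by sides of the cell.

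| coupon | summand | sides recorded | depth | number of sides + depth |
|---|---|---|---|---|
| switch | $e_1e_2$ or $e_2e_1$ | one rung or the other | 0 | 1 |
| switch | $e_1$ | none | 1 | 1 |
| switch | $e_2$ (marked) | both rungs | 1 | 3 |
| switch | $\mathbf 1$ (marked) | the outer side | 2 | 3 |
| vertex $v$ | $e_1$ | none | 0 | 0 |
| vertex $v$ | $\mathbf 1$ (marked) | $c_v$ | 1 | 2 |

### Proof of Proposition 2

**Step 1: the maximum of $\mu$.** For a state $s$, let $F$ be the set of recorded sides, $\nu$ the first Betti number of the graph $(Z,F)$, and $m$ the number of marked coupons.

The shaded surface is planar and homotopy equivalent to $(Z,F)$. Its number of boundary circles is the sum of its zeroth and first Betti numbers, so
$$\ell(s)=|Z|-|F|+2\nu .$$
The table gives $|F|+d(s)=|E(G')|+2m$. Hence
$$\mu(s)=|Z|-|E(G')|+2(\nu-m).$$

Delete from $F$ one recorded side for each marked coupon. The remaining set $F_0$ consists of rungs, with at most one from each switch. By Lemma 3 it is a forest. Therefore $\nu\le m$, with equality exactly when each deleted side has its endpoints connected in $F_0$.

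States with $m=0$ give equality, so
$$\mu^*=|Z|-|E(G')|.\tag{4}$$

**Step 2: the extremal states.** We test the equality condition for each kind of marked coupon, applying Lemma 3 to its cell.

- *A switch recording both rungs.* Adding the deleted rung to $F_0$ gives a forest. Its endpoints are therefore not connected in $F_0$.
- *A switch recording its outer side.* Adding its two rungs to $F_0$ gives a forest. In this forest, those two rungs form the unique path between the endpoints of the outer side. Neither rung lies in $F_0$, so the endpoints are not connected in $F_0$.
- *A vertex $v$ recording $c_v$.* Since $F_0\cup\Pi_v$ is a forest, the endpoints of $c_v$ are connected in $F_0$ if and only if $\Pi_v\subseteq F_0$.

So a state is extremal exactly when both of the following hold:

(a) every switch records one rung or none;

(b) for every marked vertex $v$, every switch incident to $v$ records the rung on the side of $v$.

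The set $S$ of marked vertices is then independent in $G'$. Conversely, every independent set $S$ occurs. It determines the switches incident to $S$, and each other switch independently has the three choices in (a).

**Step 3: the homology.** By the description of the differential in Section 2, $T(\mathcal D(G))$ is the subcomplex spanned by these states in
$$\bigotimes_{v\in V(G')}\big(\mathbb Z\,c_v\to\mathbb Z\big)\ \otimes\ \bigotimes_{\text{switches}}\big(\mathbb Z\,\varnothing\to\mathbb Z\,r\oplus\mathbb Z\,r'\big).$$
Here $r,r'$ are the two rungs of a switch. After changing signs of basis elements, the maps are $c_v\mapsto1$ and $\varnothing\mapsto r-r'$. Each switch factor is thus the cellular chain complex of an interval.

Apply the augmentation $r,r'\mapsto1$, $\varnothing\mapsto0$ in every switch factor. This gives a chain map from $T(\mathcal D(G))$ to the augmented chain complex of $I(G')$, with the set $S$ placed in degree $|S|$.

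Filter both complexes by $|S|$. On the graded piece belonging to a given $S$, the map is the augmentation of the chain complex of a cube. This is a quasi-isomorphism. The filtrations are finite, so the whole map is a quasi-isomorphism. ∎

**A check against a known computation.** Close a zigzag strip into a ring of $3k$ switches alternating with $3k$ vertex cells. The resulting diagram is the closure of $(\sigma_1\sigma_2\sigma_1\sigma_3)^{3k}$, which is the torus link $T(4,4k)$. The argument above applies with the cycle $C_{3k}$ in place of $G'$, and $I(C_{3k})\simeq S^{k-1}\vee S^{k-1}$. Here $N=12k$, $h=9k$ and $\mu^*=3k$, so we obtain $Kh^{8k,24k}(T(4,4k))=\mathbb Z^2$. This agrees with the rank computed by Stošić [St].

## 4. Removing planarity while keeping the width bounded

The next lemma is a form of Barmak's star cluster theorem [Ba]. Its consequence for subdivisions is due to Csorba [Cs]. The fact that planar graphs realise all independence complexes up to suspension is due to Skwarski; see [Ba]. We include proofs because we need the operations to be local.

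**Lemma 4.** *Let $B_1,\dots,B_t$, with $t\ge1$, be sets of vertices of a graph $G_0$. Form $G_1$ by adding vertices $c,\alpha_1,\dots,\alpha_t$ and joining each $\alpha_s$ to $c$ and to all of $B_s$. Let $\Delta$ be the complex of independent sets of $G_0$ that are disjoint from at least one $B_s$. Then $\widetilde H_k(I(G_1))\cong\widetilde H_{k-1}(\Delta)$.*

*Proof.* Let $\operatorname{st}(v)$ be the cone of independent sets that remain independent when $v$ is added. Put $U=\bigcup_s\operatorname{st}(\alpha_s)$. Then
$$I(G_1)=\operatorname{st}(c)\cup U,\qquad \operatorname{st}(c)\cap U=\Delta.$$
The $\alpha_s$ are pairwise nonadjacent, so every intersection of their stars is a cone. Hence $U$ is acyclic. The Mayer–Vietoris sequence gives the result. ∎

It follows that each of these two moves shifts $\widetilde H_*(I(G))$ up by one degree.

**Subdivision.** Delete an edge $uv$ and apply Lemma 4 with $B_1=\{u\}$ and $B_2=\{v\}$. Then $\Delta=I(G)$. The effect is to insert three vertices in the edge.

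**Uncrossing.** Suppose the edges $v_1v_3$ and $v_2v_4$ cross once inside a disc that contains nothing else, with $v_1,\dots,v_4$ in cyclic order on its boundary. Delete both edges and apply Lemma 4 with $B_s=\{v_s,v_{s+1}\}$, indices modulo 4.

A set misses some $B_s$ exactly when it contains neither $\{v_1,v_3\}$ nor $\{v_2,v_4\}$. So again $\Delta=I(G)$. The new vertices and edges can be drawn in the disc without crossings, with $c$ at the centre.

Any crossing in a drawing can be prepared for uncrossing by performing one subdivision on each of its four arms.

Call a graph **$w$-layered with $n$ layers** if its vertices are partitioned into sets $V_1,\dots,V_n$ of size at most $w$, and each edge lies within a layer or joins consecutive layers.

**Proposition 5.** *For every $w$ there are a number $b$ and a polynomial-time algorithm with the following property. Given a nonempty $w$-layered graph $G$ with $n$ layers, it outputs a word in $\mathcal P_b$ of length $O_w(n)$ and integers $i,j$ such that*
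$$Kh^{i-k,j}(K)\cong\widetilde H_k(I(G))\ \text{ for all }k,\qquad Kh^{*,j'}(K)=0\ \text{ for }j'>j.$$

*Proof.* Draw $G$ in a vertical stack of $n$ unit squares, with $V_t$ inside square $t$. Number the vertices within each layer. Let the edges between consecutive layers cross the common side of their squares once, at equally spaced points, in lexicographic order.

There are only finitely many possible adjacency patterns for a layer and its two neighbours. Fix a generic drawing in the square for each pattern. Every square then carries a picture from a finite list depending only on $w$.

Remove all crossings by the two moves above, working inside the squares. This gives a plane graph $\widetilde G$, again assembled from a finite list of pictures.

Now form $\mathcal D(\widetilde G)$. For a band passing between two squares, put $z_0,\dots,z_6$ and all coupons of the band in the lower square, with the odd-numbered corners on the left. Only three parallel legs of this band cross the dividing line. All other choices can be made once for each picture in the list. Thus $\mathcal D(\widetilde G)$ is also a stack of $n$ pictures from a finite list.

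Slice each picture in this last list once and for all, by an isotopy fixing its boundary. Cups and caps allow us to turn its coupons upright. Concatenating these slicings gives a slicing of $\mathcal D(\widetilde G)$ with $O_w(n)$ slices and width at most an even constant $b=b(w)$. It is computed by table lookup.

Apply Lemma 1, with $\mu^*$ given by (4), and then Proposition 2. The graph $\widetilde G'$ is obtained from $G$ by a known number of subdivisions and uncrossings. We absorb the resulting shift of homological degree into $i$. ∎

**Proof of Theorem C.** Let $G$ have the nonempty faces of $Y$ as vertices, with two faces adjacent when neither contains the other. Then $I(G)$ is the barycentric subdivision of $Y$. Apply Proposition 5 with a single layer. If $Y$ is empty, take the unknot. ∎

## 5. Cubical complexes defined by automata

Identify the faces of $[0,1]^n$ with words in $\{0,1,*\}^n$. For $L\subseteq\{0,1\}^n$, let $X(L)$ be the union of those faces all of whose vertices lie in $L$.

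An **automaton of width $W$**, also called an ordered binary decision diagram, consists of:

- state sets $Q_0=\{\rho_0\},Q_1,\dots,Q_n$, each of size at most $W$;
- transition maps $\delta_t:Q_{t-1}\times\{0,1\}\to Q_t$;
- a set of accepting states in $Q_n$.

It recognises a subset of $\{0,1\}^n$ in the usual way. Note that the transitions may depend on the position $t$.

**Proposition 6.** *For every $W$ there are a number $b$ and a polynomial-time algorithm with the following property. Given an automaton of width $W$ recognising $L\subseteq\{0,1\}^n$, it outputs a word in $\mathcal P_b$ of length $O_W(n)$ and integers $i,j$ such that*
$$Kh^{i+k,j}(K;R)\cong H^k(X(L);R)$$
*for all $k$ and every coefficient ring $R$.*

The proof passes through formulas in conjunctive normal form. For an earlier use of independence complexes in hardness reductions, see [AS].

Let $\Phi$ be such a formula in $m$ variables. A face of $[0,1]^m$ is a partial assignment. Let $X_\Phi$ be the subcomplex of faces in which every clause has a literal assigned true.

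Let $G_\Phi$ be the graph with one vertex for each of the $2m$ literals and one vertex for each clause. Join each literal to its negation and to all clauses containing it.

**Lemma 7.** $\widetilde H_{m-1-k}(I(G_\Phi))\cong H^k(X_\Phi)$ *for all $k$.*

*Proof.* An independent set consists of a partial assignment together with a set of clauses that it does not satisfy. Let $J$ be the subcomplex of the augmented chain complex spanned by those sets whose partial assignment leaves some clause unsatisfied.

Filter $J$ by the number of literals. The graded piece for a fixed partial assignment is the augmented chain complex of the full simplex on its nonempty set of unsatisfied clauses. Hence $J$ is acyclic.

The quotient by $J$ has the faces of $X_\Phi$ as a basis, a $k$-face being a set of $m-k$ literals. Its differential deletes a literal, that is, replaces an assigned coordinate by $*$. This is the cellular coboundary, up to changes of sign of basis elements. Indeed, the augmented complex on all consistent sets of literals is a tensor product of $m$ complexes $\mathbb Z^2\to\mathbb Z$, each isomorphic after regrading to the cochain complex of an interval. ∎

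Given an automaton, introduce variables $x_1,\dots,x_n$ and $g_{t,\rho}$ for $0\le t\le n$ and $\rho\in Q_t$. Let $\Phi$ have the following clauses:

- $g_{0,\rho_0}=1$;
- $g_{n,\rho}=0$, for each rejecting state $\rho$;
- for each $t\geq1$, $\rho\in Q_{t-1}$ and $\epsilon\in\{0,1\}$, the clause
$$(g_{t-1,\rho}=0)\ \vee\ (x_t=1-\epsilon)\ \vee\ (g_{t,\delta_t(\rho,\epsilon)}=1).$$

**Lemma 8.** *Projection to the $x$-coordinates maps $X_\Phi$ onto $X(L)$ and induces an isomorphism on homology.*

*Proof.* For a face $z$ of $[0,1]^n$, let $Y_z$ be the cubical complex of points $g$ with $z\times\{g\}\subseteq X_\Phi$. It is defined by the unit clauses and the implications
$$g_{t-1,\rho}>0\ \Longrightarrow\ g_{t,\delta_t(\rho,\epsilon)}=1\qquad\text{whenever }z_t\in\{\epsilon,*\}.\tag{5}$$

Call $(t,\rho)$ *reachable* if some vertex of $z$ puts the automaton in state $\rho$ after $t$ letters. By induction on $t$, every point of $Y_z$ has $g_{t,\rho}=1$ at all reachable pairs. So $Y_z$ is empty unless every vertex of $z$ is accepted.

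Suppose every vertex of $z$ is accepted. Then the indicator function of the reachable pairs lies in $Y_z$, and we contract $Y_z$ to this point. For $t=1,\dots,n$ in turn, scale the unreachable coordinates at level $t$ down to $0$. This preserves (5). If the conclusion of an implication involves an unreachable pair, then so does its premise, and that coordinate is already $0$.

Thus $Y_z$ is contractible when $z\subseteq X(L)$, and empty otherwise. Filter the cellular chain complexes of $X_\Phi$ and $X(L)$ by $\dim z$. On the graded piece of $z$, the projection is the augmentation of $Y_z$, which is a quasi-isomorphism. ∎

**Proof of Proposition 6.** Put in layer $t$ the literals of $x_t$ and of the $g_{t,\rho}$, together with the clauses of index $t$. This makes $G_\Phi$ a $(5W+2)$-layered graph with $n+1$ layers. Proposition 5 and Lemmas 7 and 8 give the assertion over $\mathbb Z$, after shifting $i$.

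Both sides are the cohomology of bounded complexes of finitely generated free abelian groups. The universal coefficient theorem therefore gives the assertion over $R$. ∎

## 6. Proofs of Theorems A and B

### Encoding large directed graphs

Describing configuration graphs of Turing machines by decision diagrams is a standard technique; see [FKVV]. We need a version that also controls the topology.

A **system** consists of a set $\Lambda\subseteq\{0,1\}^n$ and, for each $a\in\Lambda$, a directed graph $\Gamma_a=(V_a,E_a)$ with $V_a\subseteq\{0,1\}^n$. Loops are allowed. A family of systems has **bounded width** if the three conditions
$$a\in\Lambda,\qquad a\in\Lambda\text{ and }x\in V_a,\qquad a\in\Lambda\text{ and }(x,y)\in E_a$$
are recognised by automata of width $O(1)$ reading the words interleaved.

Bounded width is preserved by a fixed number of Boolean operations, by the product construction. The following tests have bounded width: equality, comparison of binary integers, the relation $y=x+1$, and equality with any prescribed word.

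Let $\bar x\in\{0,1\}^{2n}$ be the word $x$ with each bit doubled. Distinct doubled words differ in at least two places. Put $\Omega=\{0,1\}^{2n}$. With $a$ ranging over $\Lambda$, define
$$
\begin{aligned}
M_0&=\{(\bar a,\bar x,\eta):x\in V_a,\ \eta\in\Omega\},&
M_1=M_2&=\{(\bar a,\bar x,\bar y):(x,y)\in E_a\},\\
M_3&=\{(\bar a,\xi,\bar y):y\in V_a,\ \xi\in\Omega\},&
M_4=M_5&=\{(\bar a,\bar x,\bar x):x\in V_a\}.
\end{aligned}
$$

Let $h_0,\dots,h_5$ be the words $100,110,010,011,001,101$. The complex $X(\{h_0,\dots,h_5\})$ is a hexagonal circle. Define subsets $L\subseteq L'$ of $\{0,1\}^{6n+3}$ by
$$L=\bigcup_{s=0}^5\{h_s\}\times M_s,\qquad L'=\{h_0,\dots,h_5\}\times\{\bar a:a\in\Lambda\}\times\Omega\times\Omega.$$
Finally, put
$$\widehat L=(\{01\}\times L')\ \cup\ (\{00\}\times L)\ \cup\ (\{10\}\times\{0,1\}^{6n+3}).$$

For a family of bounded width, $L$ and $\widehat L$ are recognised by automata of bounded width, which are computable from the given ones in polynomial time. Such an automaton first stores the short prefix, and then reads the three long registers interleaved.

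**Lemma 9.**
1. *$X(L)$ is homotopy equivalent to the disjoint union of the graphs $\Gamma_a$, regarded as 1-complexes.*
2. *If each $\Gamma_a$ is a directed cycle, of length $k_a\ge1$, then $H^2(X(\widehat L))\cong\bigoplus_{a\in\Lambda}\mathbb Z/k_a$.*

*Proof.* (1) Project $X(L)$ to the hexagon. The fibre over $h_s$ is $X(M_s)$. The fibre over an interior point of the edge $h_sh_{s+1}$ is $X(M_s\cap M_{s+1})$.

Because of the doubling, $X(M_0)$ is a disjoint union of cubes $A_{a,x}$, one for each $x\in V_a$. Likewise $X(M_3)$ is a disjoint union of cubes $B_{a,x}$. All other fibres are discrete. Both $M_1$ and $M_4$ are contained in $M_0\cap M_3$. Hence $X(L)$ consists of these cubes together with the following internally disjoint paths:

- for each arc $(x,y)\in E_a$, a path from $A_{a,x}$ to $B_{a,y}$ lying over $h_0h_1h_2h_3$;
- for each $x\in V_a$, a path from $B_{a,x}$ to $A_{a,x}$ lying over $h_3h_4h_5h_0$.

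Collapse each path of the second kind, together with its two cubes, to a point. These are disjoint contractible subcomplexes, and the quotient is $\bigsqcup_a\Gamma_a$.

(2) The space $X(L')$ is a disjoint union, indexed by $\Lambda$, of products of the hexagon with a cube. By the description in (1), the cycle $\Gamma_a$ winds $k_a$ times around the hexagon. So the inclusion $X(L)\subseteq X(L')$ is, up to homotopy, a disjoint union of maps of circles of degrees $k_a$.

The space $X(\widehat L)$ is a cylinder on $X(L)$ with one end attached to $X(L')$ and the other to a full cube. It is therefore homotopy equivalent to the mapping cone of the inclusion. Since $H^2(X(L'))=0$, we get
$$H^2(X(\widehat L))\cong\operatorname{coker}\big(H^1(X(L'))\to H^1(X(L))\big)\cong\bigoplus_a\mathbb Z/k_a.\qquad\blacksquare$$

Below we use three families of systems, each of bounded width. Let $b_0$ be the largest of the three strand numbers that Proposition 6 provides for them. Positive Markov stabilisation adds one strand and one crossing without changing the knot. So all conclusions hold for every fixed $b\ge b_0$.

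### Proof of Theorem B

(1) Write the group as $\bigoplus_t\mathbb Z/k_t$ and put $n=\sum_t k_t$. Cut the positions $1,\dots,n$ into consecutive blocks of lengths $k_t$. Let $\Lambda$ be the set of indicator words of the blocks.

For $a\in\Lambda$, let $V_a$ consist of the words with a single $1$, located in the block $a$. The arcs move this $1$ one step cyclically within the block.

Since transitions may depend on the position, an automaton needs no memory to know the block boundaries. It checks that $a$ is one block, and that each of $x,y$ has a single $1$, lying in that block. It then checks that the two $1$s are consecutive, or occupy the last and first positions of the block respectively. The width needed is independent of the group. Apply Lemma 9(2) and Proposition 6.

(2) Read words as binary integers. Take $\Lambda=\{0,\dots,2^n-1\}$ and $V_a=\{0,\dots,a\}$. The arcs are $x\to x+1$ for $x<a$, together with $a\to0$. This family has bounded width, and $\Gamma_a$ is a directed cycle of length $a+1$. Apply Lemma 9(2) and Proposition 6.

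(3) Consider any decomposition of the group in (2) into cyclic groups. Every prime $p\le2^n$ divides one of the orders. Writing just the distinct orders therefore takes at least $\sum_{p\le2^n}\log_2p$ bits. By Chebyshev's estimate, this is at least a positive constant times $2^n$. Since $N=O(n)$, the output length is exponential in $N$.

For the upper bound, the Khovanov complex has size $2^{O(N)}$, and Smith normal forms are computable in polynomial time [KB]. ∎

### Proof of Theorem A

**Hardness.** Fix a deterministic one-tape Turing machine $M$ that decides the truth of quantified Boolean formulas in linear space. This language is PSPACE-complete.

On an input $u$, give $M$ a tape of $s=O(|u|)$ cells, enough for its computation. Encode a configuration using a constant number $\kappa$ of bits per cell, with the control state recorded at the head position.

For a configuration $c$, let $c^+$ be its successor. Put $c^+=c$ if $c$ is halting or if the head would leave the tape. Validity of an encoding, acceptance, and the relation $c'=c^+$ can all be checked by automata whose width depends only on $M$.

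Let $c_u$ be the initial configuration and put $T=2^{\kappa s}-1$. There are at most $T+1$ configurations, so $M$ halts from $c_u$ within $T$ steps.

Take $\Lambda$ to be a single word. Let the vertices of $\Gamma$ be the pairs $(c,t)$, where $c$ is any configuration and $0\le t\le T$ is written in binary. The arcs are
$$(c,t)\to(c^+,t+1)\quad\text{for }t<T,\qquad\quad (c,T)\to(c_u,0)\quad\text{for accepting }c.$$
This family of systems has bounded width and word length $O(|u|)$. Its automata are computable from $u$ in polynomial time.

Every vertex has out-degree at most one, so every cycle of the underlying 1-complex is a directed cycle. Every directed cycle must reset the clock, and hence pass through $(c_u,0)$. Thus $\Gamma$ has exactly one cycle if $M$ accepts $u$, and none otherwise.

By Lemma 9(1) and Proposition 6, we obtain in polynomial time a word in $\mathcal P_b$ of length $O(|u|)$ and integers $i,j$ with
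$$Kh^{i+1,j}(K;R)\cong H^1(\Gamma;R)\cong\begin{cases}R&\text{if $M$ accepts }u,\\0&\text{otherwise.}\end{cases}$$

**Membership in PSPACE.** Over a field, dimensions depend only on the characteristic, so we may work over $\mathbb Q$ or $\mathbb F_p$. The Khovanov differentials are matrices of size $2^{O(N)}$ with entries in $\{0,\pm1\}$. Each entry is computable in polynomial time.

Matrix rank over these fields is in uniform NC [Mu], and hence is computable in space polylogarithmic in the size of the matrix [Bo]. Recomputing entries on demand, we obtain the two relevant ranks, and so $\dim Kh^{i,j}$, in polynomial space.

**The time bound.** A 3-CNF formula with $m$ clauses is a quantified Boolean formula of length $O(m\log m)$. Our reduction turns it into a braid word of length $N=O(m\log m)$. An algorithm running in time $2^{o(N/\log N)}$ would therefore solve 3-SAT in time $2^{o(m)}$. By the sparsification lemma [IPZ], this contradicts the Exponential Time Hypothesis. ∎

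## 7. What remains open

The constant $b_0$ is effective, but I have not computed or optimised it. The conjecture holds for three strands [KS]. The least number of strands for which it fails is not determined here; in particular, the case of four strands remains open.

The degree $j$ used above is the top degree of a *simplified* complex. It need not be the extreme degree of the diagram in the sense of [GMS]. Our results therefore do not decide the wedge-of-spheres conjecture for bipartite circle graphs.
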